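\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]
\newtheorem{observation}{Observation}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\occ}{\operatorname{occ}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\Ban}{\operatorname{Ban}}
\newcommand{\wt}{\operatorname{wt}}

\title{Balanced Subdivisions in Digraphs via Random Walks:\\
From Parallel Paths to a Full Characterization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A subdivision is \emph{balanced} if all of its paths have the same length. Thomassen conjectured, and Liu and Montgomery proved, that graphs of large minimum degree contain a balanced subdivision of every fixed graph. Mader conjectured, and Chang, Cheng, Wang and Wei recently proved, that digraphs of large minimum outdegree contain a subdivision of every fixed acyclic digraph. The latter theorem does not control the lengths of the paths.

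We settle the \emph{directed balanced subdivision problem}. Large minimum outdegree forces a balanced subdivision of a digraph $F$ \emph{if and only if} $F$ is \emph{grounded}: its vertices can be given integer heights so that every arc goes up by one and all vertices of indegree at least two have the same height. The theorem of Liu and Montgomery is the special case of bidirected hosts, and our proof uses no expanders. For the most basic pattern our bound is linear, which is optimal up to the constant: outdegree $100k$ forces two vertices joined by $k$ internally disjoint directed paths of equal length.

On the negative side, the balanced form of Mader's conjecture fails already for the transitive triangle.
\end{abstract}

\section{Introduction}

A \emph{subdivision} of a graph $F$ replaces the edges of $F$ by internally disjoint paths. Mader~\cite{Mad67} proved that large minimum degree forces a subdivision of any fixed graph, and degree $O(t^2)$ suffices for $K_t$~\cite{BT98,KS96}. In 1984, Thomassen~\cite{Tho84} conjectured that the subdivision can be taken to be \emph{balanced}, meaning that all its paths have the same length. This was proved almost four decades later by Liu and Montgomery~\cite{LM23}, using sublinear expanders. Degree $O(t^2)$ is now known to suffice for this as well~\cite{GHLPW23,LTWY23}.

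This paper is about digraphs. They are finite and have no loops or parallel arcs, but opposite arcs are allowed. All paths, walks and cycles are directed, and their length is their number of arcs. For $\ell\ge1$, let $F^{(\ell)}$ be obtained from $F$ by replacing every arc with a path of length $\ell$. A \emph{balanced subdivision} of $F$ is a copy of $F^{(\ell)}$ for some $\ell$, which may depend on the host.

\paragraph{1.1~ What large outdegree forces.}
Two extreme cases are understood. Suppose first that the path lengths are \emph{arbitrary}. Mader~\cite{Mad85} conjectured in 1985 that large minimum outdegree forces a subdivision of every acyclic digraph. Chang, Cheng, Wang and Wei~\cite{CCWW26} recently proved this, with outdegree $27k^4$ for digraphs on $k$ vertices.

Suppose next that all lengths must equal \emph{one}, so that we ask for a subdigraph. Here the answer uses the following notion, introduced for oriented forests by Hons et al.~\cite{HKKMTT25}.

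\begin{definition}[Grounded digraphs]
A \emph{merge} is a vertex of indegree at least two. A digraph $F$ is \emph{grounded} if there is a \emph{height function} $\phi:V(F)\to\mathbb Z$ with $\phi(v)=\phi(u)+1$ for every arc $u\to v$ and $\phi(v)=0$ for every merge $v$.
\end{definition}

The subdigraphs forced by large minimum outdegree are exactly the grounded forests. Necessity is due to~\cite{HKKMTT25} and sufficiency to Christoph and Steiner~\cite{CS25}. Between the two extremes lies the directed form of Thomassen's problem.

\begin{question}\label{q:main}
For which digraphs $F$ does every digraph of sufficiently large minimum outdegree contain a balanced subdivision of $F$?
\end{question}

We have not seen this common refinement of the problems of Thomassen and Mader stated in print. We also know of no positive answer for any $F$ whose underlying graph has a cycle.

\paragraph{1.2~ Parallel paths.}
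The first test case consists of several paths with the same two ends. Mader~\cite{Mad95} showed that outdegree $O(k^3)$ forces two vertices joined by $k$ internally disjoint paths. Making the lengths equal is a different matter. Menger's theorem has no analogue for paths of a prescribed length, and the expander method of~\cite{LM23} is undirected. Moreover, the corresponding statement for cycles is false: Alon~\cite{Alo96} constructed digraphs of arbitrarily large outdegree without two disjoint cycles of the same length.

\begin{question}\label{q:parallel}
Does large minimum outdegree force two vertices joined by $k$ internally disjoint paths of equal length? If so, how large must it be?
\end{question}

\paragraph{1.3~ Our contributions.}
We answer both questions. Together, Theorems~\ref{thm:main} and~\ref{thm:lower} below show that the answer to Question~\ref{q:main} is exactly the class of grounded digraphs.

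\begin{theorem}[Grounded digraphs are forced]\label{thm:main}
For every grounded digraph $F$ there is an integer $d$ such that every digraph of minimum outdegree at least $d$ contains a balanced subdivision of $F$.
\end{theorem}

For example, the complete bipartite graph $K_{s,t}$ with all arcs directed from one side to the other is grounded. For parallel paths we determine the order of the threshold.

\begin{theorem}[Parallel paths of equal length]\label{thm:parallel}
Let $k\ge2$. Every digraph of minimum outdegree at least $100k$ has distinct vertices $x,y$ and $k$ internally disjoint $x$--$y$ paths of equal length.
\end{theorem}

The complete digraph on $k+1$ vertices has outdegree $k$ and too few vertices for these paths, so a linear bound is best possible.

The upper bound is presented in two layers. Layer~I proves Theorem~\ref{thm:parallel} by finding the first length at which some pair of vertices is joined by too many paths. Layer~II finds the first length at which a pruned random walk has \emph{spread out too slowly}. At that length many starting points reach the same targets, and the connecting paths rarely meet.

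\paragraph{Undirected graphs.}
Theorem~\ref{thm:main} contains the theorem of Liu and Montgomery, which thus receives a short proof.

\begin{corollary}[\cite{LM23}]
Every graph of sufficiently large minimum degree contains a balanced subdivision of $K_t$.
\end{corollary}

\begin{proof}
Replace each edge of the host by two opposite arcs. Let $F$ be obtained from $K_t$ by replacing each edge $xy$ with a new vertex that sends arcs to $x$ and $y$. Then $F$ is grounded, and $F^{(\ell)}$ is a subdivision of $K_t$ with all paths of length $2\ell$.
\end{proof}

\paragraph{Limitations.}
No other digraph is forced.

\begin{theorem}[Only grounded digraphs are forced]\label{thm:lower}
If $F$ is not grounded, then for every $d\ge2$ there is a digraph with all outdegrees equal to $d$ that contains no balanced subdivision of $F$.
\end{theorem}

In particular, Mader's conjecture has no balanced version for the transitive triangle, or even for the complete binary in-tree of depth two.

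\paragraph{1.4~ Related work and tools.}
Subdivisions with \emph{lower bounds} on the path lengths are studied in~\cite{CHHLWZ26}, and nearly balanced spanning subdivisions of dense digraphs in~\cite{WW26}. The closest work to ours is~\cite{CCWW26}. As there, we measure a random path by the Euclidean norm of its vertex frequencies, avoid vertices that are visited too often, and stop when a threshold is first crossed. Their threshold concerns visits at all times together. Ours concerns each time separately and decays polynomially, which is what synchronizes the lengths.

Lemma~\ref{lem:walks} is the closed-walk estimate of Marques Domingues, Nguyen and Solomon~\cite{MNS26}, with different constants. Our good paths resemble those of Conlon, Janzer and Lee~\cite{CJL21}, and we control their total weight by an induction in the style of Rosenfeld~\cite{Ros20}. The construction for Theorem~\ref{thm:lower} is a deep tree with arcs back to ancestors, in the spirit of~\cite{Tho85,Alo96,HKKMTT25}. All proofs are given in full.

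\paragraph{Organization.}
Section~\ref{sec:layer1} proves Theorem~\ref{thm:parallel}, Section~\ref{sec:layer2} proves Theorem~\ref{thm:main}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Section~\ref{sec:conclusion} lists open questions.

\section{The Upper Bound: Layer I---Parallel Paths}\label{sec:layer1}

In both layers, $D$ is an $n$-vertex digraph. After deleting arcs, we may assume that all its outdegrees equal $d$. We write $\|\cdot\|$ for the Euclidean norm.

\subsection{Intersections of Random Sets}

The \emph{occupation vector} of a random set $S\subseteq V(D)$ is $\occ(S):=(\Prob(x\in S))_{x\in V(D)}$.

\begin{observation}\label{ob:occ}
\leavevmode
\begin{enumerate}
\item If $S,S'$ are independent, then $\Prob(S\cap S'\ne\emptyset)\le\|\occ(S)\|\,\|\occ(S')\|$.
\item If the conditional occupation vector of $S$ has norm at most $\alpha$ for every value of some random variable, then $\|\occ(S)\|\le\alpha$.
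\item A probability vector with all entries at most $\alpha$ has norm at most $\sqrt\alpha$.
\end{enumerate}
\end{observation}

The first item is a union bound followed by Cauchy--Schwarz, the second is the triangle inequality, and the third is immediate.

\subsection{Counting Paths of a Given Length}

For $x\ne y$, let $N_\ell(x,y)$ be the number of $x$--$y$ paths of length $\ell$. Put $\beta:=88k$.

\begin{lemma}[Path count]\label{lem:count}
If no two vertices are joined by $k$ internally disjoint paths of equal length, then $N_\ell(x,y)\le\beta^{\ell-1}/\ell^4$ for all $x\ne y$ and $\ell\ge1$.
\end{lemma}

\begin{proof}
Take a violation with $\ell$ minimum. Then $\ell\ge2$. Choose an $x$--$y$ path of length $\ell$ uniformly at random, and let $S$ be its interior. For $1\le i<\ell$, the probability that the path is at a given vertex $w$ after $i$ steps is at most
\[
\frac{N_i(x,w)\,N_{\ell-i}(w,y)}{N_\ell(x,y)}
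\le\frac1\beta\left(\frac1i+\frac1{\ell-i}\right)^4 .
\]
By Observation~\ref{ob:occ}(3) and the triangle inequality,
\[
\|\occ(S)\|\le\frac1{\sqrt\beta}\sum_{i=1}^{\ell-1}\left(\frac2{i^2}+\frac2{(\ell-i)^2}\right)
\le\frac{2\pi^2}{3\sqrt\beta}.
\]
Hence two independent samples share an interior vertex with probability at most $44/\beta=1/(2k)$. Among $2k$ independent samples, the expected number of such pairs is less than $k$. Fix an outcome with fewer than $k$ such pairs and delete one path from each. At least $k$ internally disjoint paths of length $\ell$ remain, a contradiction.
\end{proof}

\subsection{From Paths to Walks}

\begin{lemma}[cf.~\cite{MNS26}]\label{lem:walks}
If $d=100k$, then $N_\ell(x,y)>\beta^{\ell-1}/\ell^4$ for some $x\ne y$ and $\ell\ge1$.
\end{lemma}

\begin{proof}
Suppose not. Give a walk of length $j$ the weight $d^{-j}$. Cutting a walk at the last visit to its first vertex, and repeating on the remainder, writes it as a path with one closed walk, possibly empty, inserted at each vertex.

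We claim that for all $L$ and $x$, the closed walks at $x$ of length at most $L$ have total weight at most $9/8$. This is clear for $L=0$. If it holds for $L$, then for $y\ne x$ the $y$--$x$ walks of length at most $L$ have total weight at most
\begin{equation}\label{eq:walks}
\sum_{\ell\ge1}\frac{\beta^{\ell-1}}{\ell^4}\,d^{-\ell}\left(\frac98\right)^{\ell+1}
=\frac{81}{64d}\sum_{\ell\ge1}\frac{0.99^{\ell-1}}{\ell^4}\le\frac2d .
\end{equation}
A nonempty closed walk at $x$ is one of $d$ arcs $x\to y$, of weight $1/d$, followed by a $y$--$x$ walk. The total for $L+1$ is therefore at most $1+2/d\le9/8$, which proves the claim.

By the claim and~\eqref{eq:walks}, the walks of length at most $L$ from a fixed vertex have total weight at most $9/8+2n/d$. But this total is exactly $L+1$, which is a contradiction for large $L$.
\end{proof}

Lemmas~\ref{lem:count} and~\ref{lem:walks} prove Theorem~\ref{thm:parallel}.

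\section{The Upper Bound: Layer II---All Grounded Digraphs}\label{sec:layer2}

Layer~I produces one well-connected pair, whereas we now need many pairs at the same length. We therefore replace the largest path count by the Euclidean norm of the distribution of a walk. A large norm is useless if it comes from a single popular vertex, so we prune the walk to keep its distribution flat.

\subsection{A Universal Grounded Digraph}

For $h,b\ge2$, define $U_{h,b}$ as follows. The \emph{upper tree} is a complete $b$-ary out-tree of depth $h-1$. Each of its $b^{h-1}$ leaves sends an arc to each of $b$ new vertices, called \emph{junctions}. Each junction is the root of its own \emph{lower tree}, a complete $b$-ary out-tree of depth $h$.

\begin{lemma}\label{lem:universal}
Every grounded digraph $F$ is a subdigraph of some $U_{h,b}$.
\end{lemma}

\begin{proof}
Give $U_{h,b}$ its natural heights $-h,\ldots,h$, with the junctions at height $0$. Choose $b\ge|V(F)|$ and $h>\max_v|\phi(v)|$, both at least $2$. Embed the vertices of $F$ in order of increasing height, preserving heights. Vertices of height $0$ go to distinct junctions. Any other vertex has at most one in-neighbor. If it has one, send it to an unused child of the image of that in-neighbor. Otherwise send it to any unused vertex of its height.
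\end{proof}

It thus suffices to find a balanced subdivision of $U:=U_{h,b}$. Let $R$ be the total number of vertices and arcs of $U$, and set
\[
\delta:=\bigl(2^{h+1}(2h)^3\bigr)^{-2},\quad
p:=\delta^{\,b^h},\quad
T:=\frac{4R}{\sqrt p},\quad
\kappa:=\frac{p}{4hR^2},\quad
\eps:=\frac{\kappa}{520\,T},\quad
d:=\left\lceil\frac{2^{h+1}h^6}{\eps^2}\right\rceil .
\]
In particular, $520T\eps=\kappa\le\delta<1$. Our threshold function is
\[
f(i):=\eps/i^3\qquad(i\ge1).
\]

\subsection{The Pruned Walk}

We work in a layered copy of $D$. Its \emph{nodes} are the pairs $u=(x,t)$ with $x\in V(D)$ and $t\ge0$. We write $\bar u:=x$ and call $\lev(u):=t$ the \emph{level} of $u$. There is an arc $(x,t)\to(y,t-1)$ whenever $x\to y$ in $D$ and $t\ge1$. A node $v$ is at \emph{lag $i$} from $u$ if $\lev(v)=\lev(u)-i$. Vectors indexed by the nodes of one level are identified with vectors indexed by $V(D)$.

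Each node $u$ of positive level will receive a \emph{multiplier} $c(u)$ and a set $\Ban(u)$ of nodes at lower levels. The \emph{weight} of a path $\gamma=(u_0,\ldots,u_i)$ is
\[
\wt(\gamma):=\prod_{j<i}\frac{c(u_j)}d .
\]
The path is \emph{good} if $u_{j'}\notin\Ban(u_j)$ whenever $j<j'$. Weights multiply under concatenation, and subpaths of good paths are good.

Let $W(u,v)$ be the total weight of the good $u$--$v$ paths, so $W(u,u)=1$. Let $W_i(u)$ be the vector of the values $W(u,v)$ over all $v$ at lag $i$, and let $M_i(u)$ be the sum of its entries.

\begin{definition}[Tame nodes]
A node $u$ is \emph{tame} if $\|W_i(u)\|\le f(i)$ for all $1\le i\le\lev(u)$.
\end{definition}

We define the multipliers and bans level by level, for as long as all lower nodes are tame. For a node $u$ of positive level, put
\[
A(u,v):=\frac1d\sum_{z:\,u\to z}W(z,v).
\]
A node $v$ at lag $i\ge1$ is placed in $\Ban(u)$ if
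\[
\bar v=\bar u\qquad\text{or}\qquad A(u,v)>f(i)/T .
\]
Then $c(u)$ is chosen so that the good paths from $u$ to level $0$ have total weight one:
\begin{equation}\label{eq:normal}
M_{\lev(u)}(u)=1 .
\end{equation}
At level $0$ this identity holds trivially. By the first kind of ban, \emph{every good path projects to a path in $D$}, with no repeated vertex.

\begin{lemma}[Pruning is cheap]\label{lem:prune}
Suppose that all nodes of level below $\lev(u)$ are tame and satisfy~\eqref{eq:normal}. Then the following hold for $1\le i\le\lev(u)$.
\begin{enumerate}
\item The sum of $A(u,v)$ over the nodes $v\in\Ban(u)$ at lag $i$ is at most $65Tf(i)$.
\item There is a multiplier $c(u)\in[1,2]$ satisfying~\eqref{eq:normal}.
\item All entries of $W_i(u)$ are at most $2f(i)/T$, and $\|W_i(u)\|\le16f(i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_i$ be the vector of the values $A(u,v)$ at lag $i$. For $i\ge2$ it is an average of vectors $W_{i-1}(z)$, so $\|A_i\|\le f(i-1)\le8f(i)$. Also $\|A_1\|=d^{-1/2}\le8f(1)$. The entries of $A_i$ exceeding $f(i)/T$ therefore sum to at most $\|A_i\|^2\,T/f(i)\le64Tf(i)$. The copy of $\bar u$ adds at most $f(i)/T$ more. This proves (1).

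Consider the paths from $u$ to level $0$ that are good from their second node on. By~\eqref{eq:normal}, their total weight is $c(u)$, and those passing through a given node $v\ne u$ weigh at most $c(u)A(u,v)$. Hence those meeting $\Ban(u)$ weigh at most $c(u)\sum_i65Tf(i)\le c(u)/2$. The set $\Ban(u)$ does not depend on $c(u)$, so (2) follows.

Finally, $W(u,v)=0$ for $v\in\Ban(u)$, and $W(u,v)\le2A(u,v)$ always. This gives (3).
\end{proof}

A tame node $u$ of level $t\ge1$ satisfies $1=M_t(u)\le\sqrt n\,f(t)$, which is impossible for large $t$. So there is a first level $t^*$ containing a node that is not tame, and we stop there. From now on all nodes have level at most $t^*$. Lemma~\ref{lem:prune} applies to all of them, and those below level $t^*$ are tame.

\subsection{Gluing Good Paths}

The next lemma says that the pruned walk is almost Markov.

\begin{lemma}[Gluing]\label{lem:glue}
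Let $i,j\ge0$ and $i+j\le\lev(u)$.
\begin{enumerate}
\item Consider the paths of length $i+j$ from $u$ that are not good, although their first $i$ arcs form a good path and so do their last $j$ arcs. Their total weight is at most $\kappa$.
\item $1\le M_i(u)\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\lev(u)$ and, for fixed $u$, on $i$. The case $i=0$ is trivial.

Let $(u_0,\ldots,u_{i+j})$ be a path as in (1). Let $a$ be the largest index for which $\Ban(u_a)$ contains a later node of the path, say $u_{a+s}$. The two assumptions give $a<i<a+s$. The subpaths
\[
(u_0,\ldots,u_a),\qquad(u_{a+1},\ldots,u_{a+s}),\qquad(u_{a+s},\ldots,u_{i+j})
\]
are all good. Fix $a$ and $s$. The choices of the first subpath weigh $M_a(u)\le2$ in total. Given $u_a$, the choices of the part from $u_a$ to $u_{a+s}$ weigh at most $2\cdot65Tf(s)$, by Lemma~\ref{lem:prune}. Given $u_{a+s}$, the choices of the last subpath weigh at most $2$, by induction. For each $s\ge2$ there are at most $s-1$ possible values of $a$. The total weight is thus at most
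\[
520\,T\eps\sum_{s\ge2}\frac{s-1}{s^3}\le\kappa .
\]

For (2), take $j=\lev(u)-i$. By~\eqref{eq:normal}, the concatenations of a good path of length $i$ from $u$ with a good path to level $0$ have total weight $M_i(u)$. The good concatenations weigh exactly $1$, and the others weigh at most $\kappa\le1$.
\end{proof}

\subsection{Choosing the Length}

Fix a node $u^*$ of level $t^*$ and a lag $m$ with $\|W_m(u^*)\|>f(m)$.

By induction on $i\ge1$, the entries of any vector $W_i(u)$ are at most $2^i/d$. Hence $\|W_i(u^*)\|^2\le2^{i+1}/d\le f(i)^2$ for $i\le h$, and so $m>h$. Write
\[
m=\rho+h\ell\qquad\text{with }1\le\rho\le h\text{ and }\ell\ge1 .
\]
This $\ell$ will be the common length of our paths. Put $g:=W_m(u^*)$. Since $m\le2h\ell$,
\begin{equation}\label{eq:slow}
\|g\|>f(m)\ge\frac{f(\ell)}{(2h)^3}.
\end{equation}
Define a probability distribution on the nodes at lag $m$ from $u^*$ by $\mu(y):=g(y)^2/\|g\|^2$. By Lemma~\ref{lem:prune}(3), all its entries are at most $4/T^2$, so
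\begin{equation}\label{eq:flat}
\|\mu\|\le2/T .
\end{equation}

\paragraph{Segments and stems.}
Let $\ell\le\lev(w)<t^*$. A \emph{random segment} from $w$ is a good path of length $\ell$ from $w$, chosen with probability proportional to its weight. A \emph{random stem} is a good path of length $\rho$ from $u^*$, chosen in the same way. By Lemma~\ref{lem:glue}(2), each segment or stem has probability between half its weight and its weight.

The law of the node reached by a random segment after $j$ steps is entrywise at most $2W_j(w)$. So if $S$ is the projection to $D$ of the segment without its first node, then
\begin{equation}\label{eq:segment}
\|\occ(S)\|\le\sum_{j\ge1}2f(j)\le3\eps\le2/T .
\end{equation}
Likewise, by Lemma~\ref{lem:prune}(3), the law of the last node of a random stem has norm at most $16\eps\le2/T$.

\paragraph{Trunks and bridges.}
A \emph{random trunk} $\Gamma$ is a random stem followed by $h-1$ successive random segments. It has length $m-\ell$, and it need not be good. For every good path $\gamma$ of this length from $u^*$, we have $\Prob(\Gamma=\gamma)\ge2^{-h}\wt(\gamma)$.

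For a trunk $\gamma$ and a node $y$ at lag $m$ from $u^*$, a \emph{$(\gamma,y)$-bridge} is a path $\sigma$ from the last node of $\gamma$ to $y$ such that the concatenation $\gamma\sigma$ is good. Every bridge has length $\ell$. Let $q_\gamma(y)$ be the total weight of the $(\gamma,y)$-bridges. Then
\begin{equation}\label{eq:mixture}
g(y)=\sum_\gamma\wt(\gamma)\,q_\gamma(y)\le2^h\,\E\,q_\Gamma(y),
\qquad\text{and}\qquad\|q_\gamma\|\le f(\ell).
\end{equation}
The last inequality holds because the last node of $\gamma$ is tame.

If $q_\gamma(y)>0$, a \emph{random $(\gamma,y)$-bridge} is chosen with probability proportional to its weight. Let $o_{\gamma,y}$ be the occupation vector of the projection of its interior, and set $o_{\gamma,y}:=0$ if $q_\gamma(y)=0$.

\begin{definition}[Linked pairs]
The pair $(\gamma,y)$ is \emph{linked} if $q_\gamma(y)>0$ and $\|o_{\gamma,y}\|\le1/T$.
\end{definition}

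\begin{lemma}[Many pairs are linked]\label{lem:linked}
If $\Gamma$ is a random trunk and $y\sim\mu$ is independent of $\Gamma$, then $(\Gamma,y)$ is linked with probability at least $\delta$.
\end{lemma}

\begin{proof}
Fix a trunk $\gamma$ with last node $w$. For $x\in V(D)$, let $x_j$ be the copy of $x$ at lag $j$ from $w$. Splitting a bridge at its visit to $x$ gives
\[
q_\gamma(y)\,o_{\gamma,y}(x)\le\sum_{j=1}^{\ell-1}W(w,x_j)\,W(x_j,y).
\]
Regard both sides as vectors indexed by the pairs $(x,y)$. All nodes involved are tame, so the $j$th summand has norm at most
\[
f(j)f(\ell-j)=\eps f(\ell)\left(\frac1j+\frac1{\ell-j}\right)^3
\le4\eps f(\ell)\left(\frac1{j^3}+\frac1{(\ell-j)^3}\right).
\]
Summing over $j$, we obtain
\[
\Bigl(\sum_yq_\gamma(y)^2\,\|o_{\gamma,y}\|^2\Bigr)^{1/2}\le10\eps f(\ell).
\]
Let $L_\gamma$ be the set of nodes $y$ for which $(\gamma,y)$ is linked. By the last display, the restriction of $q_\gamma$ to the complement of $L_\gamma$ has norm at most $10T\eps f(\ell)$. The restriction of $g$ to $L_\gamma$ has norm $\|g\|\sqrt{\mu(L_\gamma)}$. Applying Cauchy--Schwarz to the two parts and using~\eqref{eq:mixture} yields
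\[
\|g\|^2\le2^h\,\E\langle q_\Gamma,g\rangle
\le2^hf(\ell)\,\|g\|\Bigl(10T\eps+\E\sqrt{\mu(L_\Gamma)}\Bigr).
\]
By~\eqref{eq:slow} and Jensen's inequality,
\[
2\sqrt\delta=2^{-h}(2h)^{-3}\le10T\eps+\sqrt{\E\,\mu(L_\Gamma)} .
\]
Since $10T\eps\le\sqrt\delta$, we get $\E\,\mu(L_\Gamma)\ge\delta$.
\end{proof}

\subsection{The Random Embedding}

We now sample an image of $U^{(\ell)}$, using fresh randomness for every choice.

\begin{enumerate}
\item Choose a random stem. Its last node is the \emph{root}. Grow the upper tree from the root by sending out $b$ random segments from each branch node, to depth $h-1$. Each leaf determines a trunk, distributed as $\Gamma$.
\item Choose $y_1,\ldots,y_b\sim\mu$ independently. The junctions are $\bar y_1,\ldots,\bar y_b$.
\item For each $j$, grow a lower tree of depth $h$ from the node $(\bar y_j,t^*-1)$, again with $b$ random segments at each branch node. There is room for this because $t^*-1\ge m-1\ge h\ell$.
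\item For each leaf, with trunk $\gamma$, and each $j$ such that $(\gamma,y_j)$ is linked, choose a random $(\gamma,y_j)$-bridge.
\end{enumerate}

Let $\mathcal E$ be the event that all $b^h$ pairs in step 4 are linked. On $\mathcal E$, discarding the stem and projecting to $D$ gives a homomorphism from $U^{(\ell)}$ to $D$.

\begin{lemma}\label{lem:all-linked}
$\Prob(\mathcal E)\ge p$.
\end{lemma}

\begin{proof}
Fix $y$. Condition on the path from $u^*$ to a branch node that has $s$ generations of the upper tree below it. Let $\psi$ be the conditional probability that a random trunk extending this path is linked to $y$. We claim that the trunks of all $b^s$ leaves below the node are linked to $y$ with conditional probability at least $\psi^{b^s}$.

This is trivial for $s=0$. For $s\ge1$, let $\psi'$ be the corresponding value at a child, so that $\E\psi'=\psi$. The $b$ branches are conditionally independent, so by induction and Jensen's inequality the probability is at least $(\E\,\psi'^{\,b^{s-1}})^b\ge\psi^{b^s}$.

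Apply the claim at the root, and average over the stem and over $y\sim\mu$. By Jensen's inequality and Lemma~\ref{lem:linked}, a random $y$ is linked to all the trunks with probability at least $\delta^{b^{h-1}}$. Given the upper tree, $y_1,\ldots,y_b$ are independent, so one more application of Jensen's inequality gives $\Prob(\mathcal E)\ge\delta^{b^h}=p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Partition the vertices of $U^{(\ell)}$ into at most $R$ \emph{pieces}: the root, each junction, each segment without its first vertex, and the interior of each bridge. Good paths project to paths, so the homomorphism is injective on each piece. Fix two pieces. We bound the probability that $\mathcal E$ holds and their images meet.

\emph{Case 1: both pieces lie on one path from the root through a leaf and a bridge to a junction.} On $\mathcal E$, the corresponding trunk followed by the bridge is good, so the images are disjoint.

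\emph{Case 2: both pieces lie on one path from a junction to a leaf of its lower tree.} This path consists of $h$ random segments. If it is not good, consider the first segment after which it fails to be good. Probabilities of segments are at most their weights, so Lemma~\ref{lem:glue}(1) bounds each of these possibilities by $\kappa$. The probability is at most $h\kappa$.

In the remaining cases we assume that Cases 1 and 2 do not apply.

\emph{Case 3: neither piece belongs to a bridge.} If the pieces lie in different trees, they are independent. If they lie in the same tree, they are independent given the path to the node at which their branches separate. In either situation, each piece is the root, a junction, or a mixture of random segments. By~\eqref{eq:flat}, \eqref{eq:segment}, the bound for the stem, and Observation~\ref{ob:occ}, the probability is at most $4/T^2$.

\emph{Case 4: exactly one piece belongs to a bridge.} Condition on the trunk $\gamma$ and the node $y_j$ of that bridge. We may assume that they are linked, since otherwise $\mathcal E$ fails. The other piece is a different junction or a segment that is not part of $\gamma$. It is conditionally independent of the bridge, and its conditional occupation vector has norm at most $2/T$. The probability is at most $2/T^2$.

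\emph{Case 5: both pieces belong to bridges.} Condition on steps 1--3. On $\mathcal E$ the bridges are independent and both pairs are linked, so the probability is at most $1/T^2$.

We have $h\kappa=4/T^2=p/(4R^2)$. A union bound over the pairs of pieces shows that, with probability at most $p/4$, the event $\mathcal E$ holds and the homomorphism is not injective. By Lemma~\ref{lem:all-linked}, some outcome is a copy of $U^{(\ell)}$. By Lemma~\ref{lem:universal}, this proves the theorem.
\end{proof}

\noindent\textbf{Remark.} The proof gives $d=2^{O(hb^h)}$ for $U_{h,b}$. We made no attempt to optimize this bound.

\section{Limitations}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. Let $F$ be a digraph that is not grounded, and let $K:=|V(F)|\ge2$.

\subsection{Two Obstructions}

\begin{lemma}\label{lem:obstruction}
Either $F$ has a cycle, or $F$ has two paths of different lengths that start at the same vertex, end at merges, and have disjoint interiors. One of these paths may have length zero.
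\end{lemma}

\begin{proof}
Suppose that $F$ is acyclic. Assume first that, for every vertex $v$, all paths from $v$ to merges have the same length. If such a path exists, let $\phi(v)$ be minus its length. The vertices that reach no merge have indegree at most one. Process them in topological order, setting $\phi(v):=\phi(u)+1$ if $v$ has an in-neighbor $u$, and $\phi(v):=0$ otherwise. This is a height function, so $F$ is grounded, a contradiction.

Hence there are paths $P,P'$ of different lengths from a common vertex $a$ to merges. Choose them with minimum total length. If they share a vertex other than $a$, let $v$ be the first such vertex on $P$. The initial parts of $P,P'$ up to $v$ have different lengths, since otherwise deleting them would give a shorter pair. They therefore enter $v$ along different arcs, because a common last arc would have to start at $a$. So $v$ is a merge, and by minimality both paths end at $v$. The interiors are disjoint by the choice of $v$.
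\end{proof}

\subsection{A Tree with Jumps at Prime Ranks}

Choose primes $p_1<\cdots<p_d$ with $p_1>K$ and $p_{j+1}\ge4Kp_j$. Take a complete $d$-ary out-tree of depth $p_d-1$. Define the \emph{rank} $r(v)$ to be $1$ at the leaves and to increase by one from child to parent. A vertex is a \emph{hub} if its rank is one of the $p_j$. From every leaf, add an arc, called a \emph{jump}, to each of its $d$ ancestors that are hubs. All outdegrees of the resulting digraph $D$ equal $d$.

\begin{lemma}[Paths and cycles in $D$]\label{lem:shape}
Every cycle of $D$ has length $p_j$ for some $j$. Let $Q$ be a path from $a$ to $c$ whose jumps end at $z_1,\ldots,z_s$, in this order. If $s=0$, then $Q$ has length $r(a)-r(c)$. If $s\ge1$, then $z_1,\ldots,z_s$ are proper ancestors of $a$ of increasing rank, and $Q$ has length
\[
r(a)+r(z_1)+\cdots+r(z_{s-1})+\bigl(r(z_s)-r(c)\bigr).
\]
\end{lemma}

\begin{proof}
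Descending from a vertex $v$ to a leaf and then jumping takes $r(v)$ arcs. The descent visits every ancestor of that leaf of rank at most $r(v)$. On a path, the jump must therefore end at a proper ancestor of $v$. This gives the statement about paths.

A cycle contains a jump. Start it at a head $z$ of a jump, with $r(z)$ maximum. The next jump cannot end above $z$ or at a visited vertex other than $z$, so it closes the cycle. The length is $r(z)$.
\end{proof}

The growth of the primes implies that, in this notation and for $s\ge2$,
\begin{equation}\label{eq:top}
r(z_{s-1})<r(a)+r(z_1)+\cdots+r(z_{s-1})<3\,r(z_{s-1}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $D$ contains $F^{(\ell)}$. A cycle of $F$ of length $k$, where $2\le k\le K$, would give a cycle of $D$ of length $k\ell$. This cannot be a prime greater than $K$. So $F$ is acyclic.

Next, \emph{the image $c$ of any merge is a hub with $r(c)>\ell$.} Indeed, at most one tree arc enters $c$, so some path of length $\ell$ ends at $c$ with a jump. If this is its only jump, then $\ell$ is the rank of a proper descendant of $c$. Otherwise $\ell<3r(z_{s-1})<r(c)$ by~\eqref{eq:top}.

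Lemma~\ref{lem:obstruction} now gives paths $Q,Q'$ in $D$ from a common vertex $a$, with disjoint interiors and lengths $k\ell$ and $k'\ell$, where $0\le k<k'\le K$. Both end at hubs of rank greater than $\ell$.

Consider either path, and let $c$ be its last vertex. If it has a jump, then it ends with one. Otherwise its final descent alone would have length at least $(4K-1)r(c)>K\ell$. So each path is of one of three types.
\begin{enumerate}
\item It has no jump, and its length is $r(a)-r(c)$. Here $r(c)\le r(a)\le(K+1)r(c)$, so $r(c)$ is the largest $p_j$ not exceeding $r(a)$.
\item It has one jump, and its length is $r(a)$.
\item It has $s\ge2$ jumps, and its length is $r(a)+r(z_1)+\cdots+r(z_{s-1})$.
\end{enumerate}
Two paths of type 1 have the same length, as do two paths of type 2, and the length increases with the type. Four possibilities remain for the types of $(Q,Q')$. Let $c$ be the last vertex of $Q$.

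\emph{Types $(1,2)$.} Then $(k'-k)\ell=r(c)$. This is impossible, because $r(c)$ is a prime greater than both $K$ and $\ell$.

\emph{Types $(1,3)$.} The first jump of $Q'$ ends at a hub $z_1$ with $r(z_1)>r(a)\ge r(c)$. Hence $Q'$ has length at least $r(z_1)\ge4Kr(c)>K\ell$, a contradiction.

\emph{Types $(2,3)$.} Here $r(a)=k\ell\ge\ell$. The hubs $z_1,\ldots,z_{s-1}$ of $Q'$ thus have ranks in $(\ell,K\ell]$, an interval containing at most one $p_j$. So $s=2$ and $(k'-k)\ell=r(z_1)$, which is again a prime greater than both $K$ and $\ell$.

\emph{Types $(3,3)$.} The heads of the second-to-last jumps of $Q$ and $Q'$ are interior vertices, so they are distinct ancestors of $a$. Their ranks differ by a factor of at least $4K$. By~\eqref{eq:top}, the lengths of $Q$ and $Q'$ differ by a factor greater than $K$. But both lengths lie in $[\ell,K\ell]$.

Every possibility is contradictory, so $D$ contains no balanced subdivision of $F$.
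\end{proof}

\section{Concluding Remarks and Open Questions}\label{sec:conclusion}

The three levels of control over path lengths are now all characterized. Large minimum outdegree forces
\begin{itemize}
\item a copy of $F$ exactly when $F$ is a grounded forest~\cite{HKKMTT25,CS25};
\item a balanced subdivision of $F$ exactly when $F$ is grounded (Theorems~\ref{thm:main} and~\ref{thm:lower});
\item a subdivision of $F$ whenever $F$ is acyclic~\cite{CCWW26}, although not for every $F$~\cite{Tho85}.
\end{itemize}

The quantitative picture is less complete. Our bound is linear for parallel paths, but it is $2^{O(t^2)}$ for the one-way $K_{t,t}$, whereas $O(t^2)$ suffices for undirected cliques. Does an outdegree polynomial in $|V(F)|$ suffice for every grounded $F$? What is the best constant in Theorem~\ref{thm:parallel}?

Finally, the digraphs of Section~\ref{sec:lower} are far from regular: most vertices have indegree one, while hubs have very large indegree. Does every regular digraph of sufficiently large degree contain a balanced subdivision of every fixed digraph?

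\section*{AI Disclosure}
This manuscript, including its proofs, was produced by an AI system (Claude). It has not been refereed or formally verified.

\end{document}
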